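\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bZ}{\mathbb Z}

\title{Classifying Correlated Sources}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We extend Ornstein's isomorphism theorem to finite memoryless sources with any number of terminals, each of which has to be coded separately. Every such source is assembled from prime sources. We show that the joint entropies, together with the frequencies of the primes with at least three points, form a complete invariant.
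\end{abstract}

\section{Introduction}

A \emph{source} with $n$ terminals is a finite set $S$ with a strictly positive probability measure $p$ and equivalence relations $X_1,\ldots,X_n$ whose intersection is equality. Terminal $i$ sees the $X_i$-class of a random point, so a source is a joint distribution of $n$ finite random variables. We identify sources that differ by a relabeling of their points. For a set $J$ of terminals, $H_J(S)$ is the joint entropy of what the terminals in $J$ see.

Independent copies of $S$ form the Bernoulli shift $S^\bZ$, in which terminal $i$ sees an invariant sigma-algebra $\cF_i$. We write $S^\bZ\cong S'^\bZ$ if there is an isomorphism of the shifts that carries $\cF_i$ onto $\cF_i'$ for every $i$. This means that the terminals can turn one source into the other, with no communication and no error, by applying invertible stationary codes to their own sequences. When $n=1$, the question of which sources are isomorphic was settled in \cite{Or}:

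\begin{thm}[Ornstein] \label{thm:Ornstein} Two sources with one terminal give isomorphic shifts if and only if they have the same entropy.
\end{thm}

Krieger's generator theorem \cite{Kr}, the companion of Theorem \ref{thm:Ornstein}, was extended to several terminals by Avni and Weiss \cite{AW}. Their result is a zero error form of the Slepian--Wolf theorem \cite{SW}, and its conditions involve only joint entropies. For the isomorphism problem, entropies are not enough. They suffice when there are two terminals and one sees everything that the other does, by Thouvenot's relative theory \cite{Th}. But Marton \cite{Ma1,Ma2}, who treated memoryless sources with two terminals, found that noisy correlations are very rigid.

A third kind of behavior appears with three terminals. Let them see $x$, $y$ and $x+y$, where $x,y$ are independent and uniform in a finite abelian group $G$. Any two terminals are independent, and every continuous automorphism of $G^\bZ$ that commutes with the shift is a symmetry of the process. In a general source, flexible, rigid and linear pieces can be stacked on one another, each seen by its own set of terminals. We know of no earlier classification for $n\geq3$. In this paper we give one for every $n$.

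The invariants come from the operation that underlies Shannon's grouping axiom: if a certain event occurs, perform one more experiment. The \emph{audience} of a source is the set of terminals $i$ for which $X_i$ has more than one class. A subset of a source is \emph{common} to a set $I$ of terminals if it is a union of $X_i$-classes for each $i\in I$. Let $R,Q$ be sources, and let $E\subset R$ be non-empty and common to the audience of $Q$. The source $R[E,Q]$, obtained by \emph{attaching} $Q$ along $E$, is sampled by drawing $r\in R$ and, if $r\in E$, drawing an independent $q\in Q$. Terminal $i$ sees the $X_i$-class of $r$. If $q$ was drawn and $i$ is in the audience of $Q$, it also sees the $X_i$-class of $q$.

A source with at least two points is \emph{prime} if it is not of the form $R[E,Q]$ with $|R|,|Q|\geq2$. Sources with two points are prime, and we call them \emph{coins}. Every source has a \emph{decomposition}
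\[
S=R_0[E_1,P_1][E_2,P_2]\cdots[E_r,P_r],
\]
where $R_0$ is a point and the $P_j$ are prime. The \emph{frequency} of a prime $P$ in this decomposition is
\[
m_P(S)=\sum_{j:\,P_j=P}p(E_j).
\]

\begin{thm} \label{thm:main} Let $S$ and $S'$ be sources with $n$ terminals, and choose a decomposition of each. Let $\Ga$ be $\bZ$, or any countably infinite sofic group. Then $S^\Ga\cong S'^\Ga$ if and only if
\begin{enumerate}
\item $H_J(S)=H_J(S')$ for every set $J$ of terminals.
\item $m_P(S)=m_P(S')$ for every prime $P$ that is not a coin.
\end{enumerate}
\end{thm}

For $n=1$ all primes are coins, and we get back Theorem \ref{thm:Ornstein}. For the sources $(x,y,x+y)$, the only possible attachments are direct products of Latin squares. Thus $\bZ/4$ gives a prime and $(\bZ/2)^2$ does not, and the two processes are not isomorphic although they have the same Slepian--Wolf region. In general, a decomposition can be found from the joint distribution by a finite search.

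\begin{cor} \label{cor:main} Let $P$ be a prime that is not a coin, and let $R,S,S'$ be sources.
\begin{enumerate}
\item The number $m_P(S)$ does not depend on the decomposition of $S$.
\item If $S^\Ga\cong P^\Ga$, then $S$ is a relabeling of $P$.
\item If $(S\times R)^\Ga\cong(S'\times R)^\Ga$, or if $(S^k)^\Ga\cong(S'^k)^\Ga$ for some $k\geq1$, then $S^\Ga\cong S'^\Ga$.
\end{enumerate}
\end{cor}

We consider exact codes only. The approximate equivalence of long blocks, studied by Matveev and Portegies \cite{MP}, is not addressed here.

The sufficiency of the two conditions (Proposition \ref{prop:sufficient}) is proved in Section \ref{sec:attach}, by moving attached pieces from one event to another. Most of the work goes into their necessity. From a measurable isomorphism we extract finitary operations on the primes, by freezing all but finitely many coordinates. In Section \ref{sec:germs} we show that these operations can only copy coordinates or erase them on the reduced components of any bipartite graph they preserve (Proposition \ref{prop:copy}). In Section \ref{sec:primes} we deduce a form of Fitting's lemma for primes (Proposition \ref{prop:prime}). In Section \ref{sec:proof} we use it to read the frequencies off the entropies of certain factors of self-joinings. Section \ref{sec:prelim} collects what we need about one and two terminals.

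The algebraic part follows the pattern of the Krull--Schmidt theorem and uses tools of universal algebra. Idempotent polynomials and covering pairs of congruences are used as in Hobby and McKenzie \cite{HM}. The difference term and the term condition come from the commutator theory of Gumm, Herrmann and others, see \cite{FM}. The forms that we need are proved below.

\section{Preliminaries} \label{sec:prelim}

The group $\Ga$ acts on sequences by $(\ga x)_{\ga'}=x_{\ga^{-1}\ga'}$. Sigma-algebras are taken modulo null sets. For $\Ga=\bZ$ the next theorem is classical. In general, the first part is due to Seward \cite{Se2}, and the second combines \cite{Bo1} with \cite[Section 3]{Se1}. Soficity is used in this paper only through the second part.

\begin{thm} \label{thm:entropy}
\begin{enumerate}
\item Bernoulli shifts over $\Ga$ whose bases are standard probability spaces of equal entropy are isomorphic.
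\item Let $A$ be a finite set, and let $\nu$ be an invariant measure on $A^\Ga$ that is isomorphic to a Bernoulli shift with a finite base of entropy $h$. Then the one-coordinate marginal of $\nu$ has entropy at least $h$, with equality only if $\nu$ is a product measure.
\end{enumerate}
\end{thm}

In particular, isomorphic Bernoulli shifts with finite bases have the same base entropy.

\begin{defn} A \emph{graph} is a source with two terminals. Its points are called edges, and the classes of $X_1$ and $X_2$ are called left and right vertices.
\begin{enumerate}
\item Two vertices on the same side are \emph{twins} if they induce the same conditional distribution on the other side.
\item A graph is \emph{reduced} if no two distinct vertices are twins.
\item A graph is \emph{irreducible} if it is connected and reduced, has at least two edges, and is not a product of two graphs with at least two edges each.
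\end{enumerate}
\end{defn}

Isomorphisms of graphs preserve the sides and the measure. Twins have the same neighbors. They correspond to equal rows or equal columns of the matrix $p(u,v)/p(u)p(v)$, so identifying twins produces a reduced graph. When this is done to a connected component, with its conditional measure, we call the result a \emph{reduced component}. Every reduced component is a product, possibly empty, of irreducible graphs. An irreducible graph has at least two vertices on each side, and an isomorphism of irreducible graphs is determined by its action on the right vertices.

On a countable product of graphs, let $\cL$ and $\cR$ be the sigma-algebras generated by the left and by the right vertices of the coordinates, and let $\bE_\cL,\bE_\cR$ be the conditional expectations. An \emph{isomorphism} of two such products is an isomorphism of measure spaces that preserves $\cL$ and $\cR$. The statement about components in the next lemma goes back to \cite{GK}.

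\begin{lem} \label{lem:canonical} An isomorphism between countable products of graphs preserves the three sigma-algebras generated, respectively, by the components, the left twin classes, and the right twin classes of the coordinates.
\end{lem}

\begin{proof} The operators $(\bE_\cL\bE_\cR)^k$ converge strongly to the conditional expectation on the first sigma-algebra. The second is generated by the range of $\bE_\cL\bE_\cR$, and the third by the range of $\bE_\cR\bE_\cL$. These statements hold for one graph, and they pass to products by considering products of functions of single coordinates.
\end{proof}

Two points of a product are \emph{homoclinic} if they differ in finitely many coordinates. The following is a form of the rigidity found by Marton. We need it without stationarity, so we include a proof. The use of convex sets is borrowed from the theory of Cartesian products of graphs, see \cite{HIK}.

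\begin{lem} \label{lem:rigid} Let $\Psi:\prod_sG_s\to\prod_tG'_t$ be an isomorphism between countable products of irreducible graphs, all taken from a finite list. For almost every $x$ there are a bijection $s\mapsto t(s)$ and isomorphisms $g_s:G_s\to G'_{t(s)}$ such that $\Psi(y)_{t(s)}=g_s(y_s)$ for all $s$ and all $y$ homoclinic to $x$.
\end{lem}

\begin{proof} Put $T=\bE_\cL\bE_\cR$. Choose $r$ such that, for every graph in the list, the Markov matrices $T^r$ and $(T^*)^r$ have positive entries. The range of $T^r=(TT^*)^{r-1}T$ equals that of $T$. Since the graph is reduced, two edges have the same row in $T^r$ only if they have the same left vertex. The same holds for $(T^*)^r$ and right vertices. Hence the function
\[
d(a,b)=-\log\sum_c\sqrt{T^r(a,c)T^r(b,c)}-\log\sum_c\sqrt{(T^*)^r(a,c)(T^*)^r(b,c)}
\]
on pairs of edges is finite, symmetric and non-negative, and it vanishes only for $a=b$.

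On the product, the rows of these two operators are product measures, and the Hellinger affinity of product measures is the product of the affinities. As $\Psi$ intertwines the operators,
\[
\sum_sd(x_s,y_s)=\sum_td(\Psi(x)_t,\Psi(y)_t)
\]
for all $x,y$ in a set of full measure. The sum is finite exactly for homoclinic pairs. The homoclinic saturation of a null set is null. So, after discarding null sets, $\Psi$ maps homoclinic classes onto homoclinic classes. We may also assume that on each class it preserves the relations of having the same left vertices and of having the same right vertices, as well as the Radon--Nikodym ratios $\prod_sp(x_s)/p(y_s)$.

Fix a class, and give it the shortest path metric defined by $\sum_sd$. This metric is a sum of metrics on the coordinates, and $\Psi$ is an isometry. Call a set convex if it contains every point that is metrically between two of its points. A \emph{line}, that is, a set obtained by varying one coordinate $s$, is convex. A convex set is closed under mixing the coordinates of two of its points, so the image of a line is a finite box $\prod_tC_t$. By the previous paragraph, $G_s$ is isomorphic to the product of the graphs formed by the edge sets $C_t$. Hence only one $C_t$ has more than one element. Applying the same argument to $\Psi^{-1}$, we see that $\Psi$ maps lines onto lines, by graph isomorphisms.

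This defines $t(s)$ and $g_s$ at each point $x$ of the class. Let $x'$ and $x''$ be obtained from $x$ by changing two different coordinates, one each. Apart from $x$, the only point collinear with both is the one obtained by making both changes. So $\Psi$ preserves such squares, and $t(s)$ and $g_s$ are the same at all points of the class.
\end{proof}

\section{Attaching and Re-attaching} \label{sec:attach}

For a non-empty set $I$ of terminals, let $K_I$ be the equivalence relation generated by the $X_i$, $i\in I$. The sets common to $I$ are the unions of $K_I$-classes.

\begin{lem} \label{lem:basic}
\begin{enumerate}
\item Every source has a decomposition.
\item If $P$ is a prime with audience $I$ and is not a coin, then $P$ is a single $K_I$-class.
\item Given a decomposition of $S$, let $h_I(S)$ be the sum of $p(E_j)H(P_j)$ over the coins $P_j$ with audience $I$. If $S$ and $S'$ satisfy the two conditions of Theorem \ref{thm:main}, then $h_I(S)=h_I(S')$ for all $I$.
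\end{enumerate}
\end{lem}

\begin{proof} The first claim follows by induction on the number of points, using
\begin{equation} \label{eq:assoc}
R[E,Q[F,P]]=R[E,Q][E\times F,P].
\end{equation}
For the second, suppose that there are several $K_I$-classes. If one of them has two or more points, it is attached to the source obtained by collapsing it to a point. Otherwise the same is true of any set of two points. Both cases contradict primality, as $|P|\geq3$.

For the third, note that $H_J(R[E,Q])=H_J(R)+p(E)H_J(Q)$. Therefore
\[
H_J(S)=\sum_{P\text{ not a coin}}m_P(S)H_J(P)+\sum_{I\cap J\neq\emptyset}h_I(S),
\]
and the numbers $h_I(S)$ are recovered by M\"obius inversion.
\end{proof}

\begin{defn} A \emph{system} $Z$ is an ergodic probability preserving action of $\Ga$ with invariant sigma-algebras $\cF_1,\ldots,\cF_n$. Let $Q$ be a source with audience $I$, and let $E\in\bigcap_{i\in I}\cF_i$. The system $Z[E,Q]$ is obtained by adding to $z\in Z$ an independent sample of $Q$ at each $\ga$ with $\ga^{-1}z\in E$. For $i\in I$, the $X_i$-classes of these samples are added to $\cF_i$.
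\end{defn}

Thus $R[E,Q]^\Ga=R^\Ga[E,Q]$, where $E$ is regarded as a condition on the coordinate at the identity.

\begin{lem} \label{lem:move} Let $E_1,\ldots,E_r$ and $E_1',\ldots,E'_{r'}$ be two lists of sets in $\bigcap_{i\in I}\cF_i$ whose measures have the same sum. Then
\[
Z[E_1,Q]\cdots[E_r,Q]\cong Z[E'_1,Q]\cdots[E'_{r'},Q],
\]
by an isomorphism that is the identity on $Z$.
\end{lem}

\begin{proof} The action on $\bigcap_{i\in I}\cF_i$ is ergodic. By exhaustion, the formal disjoint union of the $E_j$ can be cut into countably many pieces $A_k$ in this sigma-algebra, such that translates $g_kA_k$ partition the formal disjoint union of the $E'_j$. When $\ga^{-1}z\in A_k$, move the corresponding sample from $\ga$ to $\ga g_k^{-1}$. Each terminal in $I$ can perform this move and can undo it.
\end{proof}

Let $Y_I(h)$ be a Bernoulli shift with base entropy $h$ that is seen completely by the terminals in $I$ and not at all by the others. By Theorem \ref{thm:entropy}, it is unique up to isomorphism. The next proof applies Ornstein's theorem along a subrelation, as in \cite{Bo2,Se2}.

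\begin{lem} \label{lem:coin} If $C$ is a coin with audience $I$, then $R[E,C]^\Ga\cong R^\Ga\times Y_I(p(E)H(C))$.
\end{lem}

\begin{proof} We may assume that $p(E)<1$. The factor of $R^\Ga$ generated by $E$ is then a non-trivial Bernoulli shift, so it is free and non-atomic. It is seen by all terminals in $I$. Inside this factor, split $E$ into countably many sets $E_j$ of measures $1/r_j$, with $r_j$ integers. Choose an aperiodic transformation of $E_j$ that moves points within their $\Ga$-orbits \cite[Lemma 3.25]{JKL}. For $\Ga=\bZ$, the first return map will do. It arranges the coins attached along $E_j$ in two-sided sequences, in an equivariant way.

Let $C_j$ be a coin with audience $I$ and entropy $H(C)/r_j$. Applying Theorem \ref{thm:Ornstein} along these sequences, replace each sample of $C$ by $r_j$ samples of $C_j$. By Lemma \ref{lem:move}, spread these out so that there is one sample of $C_j$ at every $\ga$. The result is the product of $R^\Ga$ with a Bernoulli shift of base entropy $\sum_jH(C)/r_j=p(E)H(C)$.
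\end{proof}

\begin{prop} \label{prop:sufficient} If $S$ and $S'$ satisfy the two conditions of Theorem \ref{thm:main}, then $S^\Ga\cong S'^\Ga$.
\end{prop}

\begin{proof} Consider two consecutive attachments of primes, $R[E,P][E',P']$, with audiences $I$ and $I'$. Suppose that $I'\not\subset I$, or that $I'=I$ and $P$ is not a coin. Then $E'$ does not split any set $\{r\}\times P$. In the first case this is because some terminal in $I'$ does not see $P$, and in the second it follows from Lemma \ref{lem:basic}. So $E'$ is the preimage of a subset of $R$ that is common to $I'$, and the two attachments can be interchanged.

Order the sets of terminals linearly, so that every set precedes its proper subsets. By such interchanges, both decompositions can be sorted by audience. Within each audience, we put first a block of coins and then one block for each of the other primes, in a fixed order.

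We proceed block by block. Suppose that the sources $R,R'$ built before a given block satisfy $R^\Ga\cong R'^\Ga$. By Lemmas \ref{lem:coin} and \ref{lem:basic}, a block of coins with audience $I$ multiplies both systems by $Y_I(h_I(S))$. In the block of any other prime $P$, all the attaching sets come from $R$, respectively $R'$, by the first paragraph. On both sides their measures add up to $m_P(S)$, so Lemma \ref{lem:move} applies.
\end{proof}

\section{Germs and Polynomials} \label{sec:germs}

In this section and the next we assume that $S^\Ga\cong S'^\Ga$. Let $[E_j,P_j]$ and $[E'_j,P'_j]$ be the attachments in the two decompositions. The finitely many distinct primes that occur in them, coins included, are called \emph{sorts}.

Choose a source $V$ with at least two points that is seen completely by every terminal, and that contains events $D_j,D'_j$ of probabilities $p(E_j),p(E'_j)$. Applying Lemma \ref{lem:move} once for each $j$, we get
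\[
V^\Ga\times S^\Ga\cong Z:=\big(V[D_1,P_1]\cdots[D_r,P_r]\big)^\Ga.
\]
Define $Z'$ in the same way from $S'$. We obtain an isomorphism of systems $\Phi:Z\to Z'$ that is the identity on $V^\Ga$.

A point of $Z$ consists of $v\in V^\Ga$ and of an element of $P_j$ for each \emph{site} $(j,\ga)$ with $v_\ga\in D_j$. More generally, let $B=(B_P)$ be a family of finite sets with strictly positive probability measures, indexed by the sorts. Define Bernoulli shifts $Z(B)$ and $Z'(B)$ by sampling $B_P$ in place of $P$. If $\xi$ is a family of equivalence relations on the sets $B_P$, let $\cF(\xi)$ be the sigma-algebra generated by $v$ and the $\xi$-classes at all sites.

\begin{defn} Let $\Psi:Z(B)\to Z'(B)$ be an isomorphism that preserves $v$. Fix sites $s_1,\ldots,s_l$ of the domain and a site $t$ of the range. A point $z$ at which these sites are present defines a function of $l$ variables: put the variables at $s_1,\ldots,s_l$, keep the rest of $z$, apply $\Psi$, and read the value at $t$. A function that arises in this way from a set of $z$ of positive measure is a \emph{germ} of $\Psi$.
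\end{defn}

By countability, almost every $z$ defines only germs. Changing the values at finitely many sites preserves null sets. Hence, if $\Psi$ preserves $\cF(\xi)$, its germs take $\xi$-equivalent arguments to $\xi$-equivalent values.

\begin{defn}
\begin{enumerate}
\item A \emph{polynomial} is a map from a finite product of sorts to a sort that is composed of germs of $\Phi$, germs of $\Phi^{-1}$, projections and constants.
\item An \emph{invariant relation} is a family of non-empty sets $B_P\subset P^k$, for a fixed $k$, that is closed under the coordinatewise action of all polynomials.
\item A \emph{congruence} of $B$ is a family of equivalence relations on the sets $B_P$ that is respected by all polynomials. When $B$ is not mentioned, we mean $B_P=P$.
\end{enumerate}
\end{defn}

The relations $X_i$ are congruences. So are intersections of congruences, and the equivalence relations generated by unions of congruences. For a sort $A$, the polynomials $A^l\to P$, regarded as tuples indexed by $A^l$, form an invariant relation as $P$ varies.

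Since constants are polynomials, $B_P$ contains the diagonal. It therefore carries a strictly positive measure all of whose $k$ marginals equal the measure of $P$. We always give $B_P$ the unique measure of maximal entropy with these marginals. This measure is also strictly positive, because $-x\log x$ has infinite slope at $0$. In this way $Z(B)$ becomes a $k$-fold self-joining of $Z$ over $V^\Ga$.

\begin{prop} \label{prop:joining} Let $B$ be an invariant relation, and let $\Psi=\Phi\times\cdots\times\Phi$.
\begin{enumerate}
\item $\Psi$ is an isomorphism from $Z(B)$ to $Z'(B)$.
\item $\Psi$ preserves $\cF(\xi)$ for every congruence $\xi$ of $B$.
\item Every germ of $\Phi$, acting coordinatewise on $B$, is a germ of $\Psi$.
\end{enumerate}
\end{prop}

\begin{proof} Let $(z^1,\ldots,z^k)$ be any self-joining of $Z$ over $V^\Ga$ whose value at every site lies in $B$. We first show that its image has the same property. Let $y$ be one more point of $Z$ over the same $v$, conditionally independent of the others. For a finite set $F$ of sites, let $z^{i,F}$ agree with $z^i$ on $F$ and with $y$ elsewhere. The tuple $(\Phi(z^{i,F})_t)_{i\leq k}$ is obtained by applying one germ, the one defined by $y$, to elements of $B$. So it lies in $B$. The point $z^{i,F}$ has the same distribution as $z^i$, and $\Phi(\cdot)_t$ can be approximated by functions of $v$ and finitely many sites. Thus $\Phi(z^{i,F})_t\to\Phi(z^i)_t$ in probability as $F$ grows, which proves the assertion.

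The base of $Z'(B)$ is the only distribution of maximal entropy among those with values in $B$, a common $V$-coordinate and the correct $k$ marginals. This follows by conditioning on the $V$-coordinate and using subadditivity. The one-coordinate marginal of the image of $Z(B)$ is one of these distributions. By Theorem \ref{thm:entropy}, its entropy is at least the base entropy of $Z(B)$. By symmetry, the base entropies of $Z(B)$ and $Z'(B)$ are equal. The equality case of the same theorem now shows that the image is $Z'(B)$.

For the second claim, regard $\xi$ as an invariant relation of $2k$-tuples. Apply the first paragraph to the relatively independent self-joining of $Z(B)$ over $\cF(\xi)$. We find that the $\xi$-classes of the image are $\cF(\xi)$-measurable. The same holds for $\Psi^{-1}$.

For the third, let $\Omega\subset Z$ be a set of positive measure on which fixed sites define the germ $f$. Choose a cylinder in which $\Omega$ has conditional probability greater than $1-1/k$. In $Z(B)$, the event that all the $z^i$ lie in this cylinder has positive probability. Given this event, each $z^i$ is distributed as a point of $Z$ conditioned on the cylinder. So with positive probability all the $z^i$ lie in $\Omega$.
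\end{proof}

The factor $\cF(\xi)$ is a Bernoulli shift. Comparing base entropies, we get:

\begin{cor} \label{cor:count} If $\xi$ is a congruence of an invariant relation $B$, then
\[
\sum_Pm_P(S)H(B_P/\xi)=\sum_Pm_P(S')H(B_P/\xi),
\]
where $P$ runs over all sorts.
\end{cor}

\begin{defn}
\begin{enumerate}
\item A \emph{link} is an invariant relation $B$ with two congruences $\al,\be$. For every sort $P$ it defines a graph, whose left and right vertices are the $\al$-class and the $\be$-class of a random element of $B_P$.
\item A map between finite products of irreducible graphs is a \emph{copying map} if each output coordinate is either constant or the image of one input coordinate under an isomorphism.
\end{enumerate}
\end{defn}

Given a link, we fix a factorization of each of its reduced components into irreducible graphs.

\begin{prop} \label{prop:copy} In every link, the relations of lying in the same component, of having twin left vertices, and of having twin right vertices are congruences. The maps that polynomials induce from products of reduced components to reduced components are copying maps.
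\end{prop}

\begin{proof} By Proposition \ref{prop:joining}, for almost every $v$ the map $\Psi$ induces an isomorphism between two countable products of graphs. By Lemma \ref{lem:canonical}, its germs respect the three relations.

Condition also on the components at all sites, and pass to twin classes. We get isomorphisms between products of irreducible graphs, to which Lemma \ref{lem:rigid} applies. Its conclusion holds at almost every point of $Z(B)$. Hence it holds at all finite modifications of almost every point, including those that change components. So the germs of $\Psi$ induce copying maps. These include the germs of $\Phi$, and the germs of $\Phi^{-1}$ are treated in the same way. Both assertions hold for constants and projections and are preserved by composition.
\end{proof}

We write $x\equiv_\xi y$ for equivalence under a congruence $\xi$. A polynomial $f:A\to A$ is \emph{$\xi$-trivial} if $f(x)\equiv_\xi x$ for all $x\in A$. Fix an integer $N$ divisible by $|A|!$ for every sort $A$. For any map $f:A\to A$, the iterate $f^N$ is idempotent, and it is the identity on every set that $f$ permutes.

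\begin{lem} \label{lem:poly} Let $A$ be a sort, let $\xi$ be a congruence, and let $f,f':A\to A$ be polynomials.
\begin{enumerate}
\item If $f$ fixes all right vertices of a link in the sort $A$, then it takes each left vertex to a twin.
\item If $f$ is $\xi$-trivial, there is a polynomial $d:A^2\to A$ such that $d(f(x),x)=x$ and $d(x,y)\equiv_\xi x$ for all $x,y$.
\item Suppose that $f(x)\equiv_\xi f'(x)$ for all $x$, that $f$ permutes a set $U\subset A$, and that $f'(U)\subset U$. If all $\xi$-trivial polynomials of $A$ are permutations, then $f'$ permutes $U$.
\end{enumerate}
\end{lem}

\begin{proof} In the first claim, $f$ maps each component to itself. A copying map that fixes all right vertices copies each coordinate from itself, by an isomorphism that fixes the right vertices. Such a map is the identity.

For the second claim, take the link whose elements are the polynomials $h$ defined on $A^2$. The left vertex of $h$ is the function $x\mapsto h(f(x),x)$, and its right vertex is $h$ modulo $\xi$. Let $\pi_1,\pi_2$ be the projections. By the first claim, the left vertices of $\pi_2$ and $f\pi_2$ are twins. The second of these is also the left vertex of $\pi_1$. Since twins have the same neighbors, some $d$ has the left vertex of $\pi_2$ and the right vertex of $\pi_1$.

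For the third claim, compose $f$ and $f'$ with $f^{N-1}$, so that $f$ becomes the identity on $U$. Take the link whose elements are the polynomials $g$ defined on $A$, with left vertex $g|_U$ and right vertex $g$ modulo $\xi$. Write $\iota$ and $u$ for the left vertices of $\mathrm{id}$ and $f'$. The elements $\mathrm{id},f,f'$ lie in one component. Composition with $f$ and composition with $f'$ map this component to itself, and they act in the same way on right vertices. Moreover,
\[
f\iota=\iota,\qquad fu=u,\qquad f'\iota=u.
\]
Consider a coordinate of the reduced component. If $f$ is constant at this coordinate, then $\iota$ and $u$ agree there by the first two equations. Otherwise $f$ copies it from some input coordinate. Then $f'$ copies it from the same input by the same isomorphism, and $\iota$ and $u$ agree there by the first and third equations. So $\iota$ and $u$ are twins. Hence some $\xi$-trivial polynomial agrees with $f'$ on $U$, and $f'$ is injective on $U$.
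\end{proof}

\section{Polynomials on a Prime} \label{sec:primes}

\begin{defn}
\begin{enumerate}
\item A \emph{layer} is a pair of congruences $\de\subsetneq\mu$ with no congruence strictly between them. It lies \emph{below} a congruence $\theta$ if $\mu\subset\theta$. A \emph{cell} of the layer is a $\mu$-class in some sort, taken modulo $\de$, with its conditional measure.
\item A link $(B,\al,\be)$ is \emph{adapted} to the layer if, for some fixed coordinate of $B$, the relation $\al$ is $\de$-equivalence of this coordinate, and $\be$ implies $\mu$-equivalence of this coordinate.
\item The layer is \emph{rigid} if some adapted link has two left vertices that lie in one component and are not twins.
\end{enumerate}
\end{defn}

The left vertices of an adapted link are the $\de$-classes. By Proposition \ref{prop:copy}, its twins and its components define two congruences between $\de$ and $\mu$. If they differ, they are $\de$ and $\mu$, and the cells are the left sides of the reduced components. Thus every cell of a rigid layer is a product, possibly empty, of non-trivial probability spaces. In a map of such cells induced by a polynomial, each output coordinate is either constant or the image of one input coordinate under a measure preserving bijection.

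Fix a sort $A$ and a non-empty set $I$ of terminals, and put
\[
K=K_I,\qquad O=\bigcap_{j\notin I}X_j,\qquad\theta=K\cap O.
\]
So $K$ describes what the terminals in $I$ know in common, and $O$ describes what the other terminals know together. An empty intersection is the full relation. We shall use the following condition:
\begin{equation} \label{eq:G}
\text{for each $i\in I$, all $(O\cap X_i)$-trivial polynomials of $A$ are permutations.}
\end{equation}

\begin{lem} \label{lem:affine} Assume (\ref{eq:G}), and let $\de\subsetneq\mu$ be a layer below $\theta$ that is not rigid. Then its cells in $A$ can be made into abelian groups, so that all polynomials $A^l\to A$ induce affine maps. The measure on each of these cells is uniform.
\end{lem}

\begin{proof} We may assume that $\de\neq\mu$ on $A$. All elements below are in $A$, and $\equiv$ means $\equiv_\de$. Since the layer is not rigid, the two sides of any component of an adapted link are independent. In particular, every such component is a complete bipartite graph.

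\begin{enumerate}
\item{\it A difference polynomial:} There is a polynomial $M:A^3\to A$ with
\[
M(x,x,z)=z\quad\text{for all }x,z,\qquad M(a,b,b)\equiv a\quad\text{for all }a\equiv_\mu b.
\]
Start with $M(x,y,z)=z$. Suppose that $M$ satisfies the first identity, and satisfies the second for the pairs in a set $\Sigma$. We add one more pair $a\equiv_\mu b$. Consider the adapted link whose elements are the polynomials on $A^3$. The left vertex is the value at $(a,b,b)$ modulo $\de$. The right vertex records the values at all triples $(x,x,z)$, the values modulo $\de$ at $(a',b',b')$ for $(a',b')\in\Sigma$, and the value modulo $\mu$ at $(a,b,b)$. The polynomial $M(x,y,y)$ has the same left vertex as $M$ and the same right vertex as the projection $x$. By completeness, some polynomial has the left vertex of $x$ and the right vertex of $M$, as required.

\item{\it Moving pairs:} If $a\equiv_\mu b$, $a\not\equiv b$ and $c\equiv_\mu c'$, then there is a polynomial $u$ with $u(a)\equiv c$ and $u(b)\equiv c'$. Indeed, let $u$ run over the polynomials from $A$ to all sorts. The equivalence relation generated by $\de$ and the pairs $(u(a),u(b))$ is a congruence, so it equals $\mu$. On $A/\de$ these pairs form a reflexive relation that is contained in $\mu$ and is closed under $M$. Applying $M$ to $(x,x),(x,y),(y,y)$ gives $(y,x)$, and applying it to $(x,y),(y,y),(y,z)$ gives $(x,z)$. So this relation is already an equivalence relation.

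\item{\it The term condition:} Let $t$ be a polynomial on $A$, and let $a\equiv_\mu b$ and $c\equiv_\mu c'$ be tuples. We claim that
\[
t(a,c)\equiv t(b,c)\quad\Longrightarrow\quad t(a,c')\equiv t(b,c').
\]
Suppose not. Changing $c$ one coordinate at a time, and using Step 2 for $a,b$, we may assume that all four are single elements. The polynomial
\[
f(z)=M(t(a,z),t(b,z),t(b,c'))
\]
takes values in one $\mu$-class, and $f(c)\equiv t(b,c')\not\equiv t(a,c')\equiv f(c')$. Since $\mu\subset K$, there is a path from $c$ to $c'$ each of whose steps lies in some $X_i$ with $i\in I$. Applying $f$ to a suitable step, we get a pair that lies in $\mu\cap X_i$ and not in $\de$. By Step 2, a polynomial maps this pair to $(c,c')$ modulo $\de$. So we may assume that $(c,c')$ itself lies in $\mu\cap X_i\subset O\cap X_i$.

Using Step 2 again, compose $t$ with a polynomial so that $t(a,c')\equiv a$ and $t(b,c')\equiv b$. Then
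\[
g(x)=M(t(x,c),t(x,c'),x)
\]
is $(O\cap X_i)$-trivial, and $g(a)\equiv t(a,c)\equiv t(b,c)\equiv g(b)$. By (\ref{eq:G}), $g^N$ is the identity. So $a\equiv b$, a contradiction.

\item{\it The group structure:} Let $t$ be a polynomial on $A$, and let $x\equiv_\mu y\equiv_\mu z$ be tuples. Put $F(u,w)=M(t(x),t(u),t(M(u,y,w)))$. Then $F(x,y)\equiv t(x)\equiv F(y,y)$. By Step 3, $F(x,z)\equiv F(y,z)$, that is,
\[
t(M(x,y,z))\equiv M(t(x),t(y),t(z)).
\]
In particular, $M$ commutes with itself on each cell. Choose a point $0$ in the cell. As is standard, $x+y=M(x,0,y)$ is then an abelian group law, with $M(x,y,z)=x-y+z$. The displayed identity says that polynomials are affine.

\item{\it The measure:} Let $B_A$ be the set of quadruples that lie in one $\mu$-class and satisfy $x_1+x_4=x_2+x_3$ in its cell. It is closed under polynomials on $A$, and its polynomial images in the other sorts complete it to an invariant relation. Take $x_1$ as the left vertex and $(x_2,x_3)$ as the right vertex, both modulo $\de$. This link is adapted, and each cell in $A$ gives one component. So, given the cell, $x_1$ is independent of $(x_2,x_3)$. The measure of maximal entropy is symmetric in $x_1$ and $x_4$, so $x_4$ is also independent of $(x_2,x_3)$. Thus the distribution of $c-x_1$ does not depend on $c$, and $x_1$ is uniform. \qedhere
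\end{enumerate}
\end{proof}

\begin{lem} \label{lem:measure} Let $Y,Y'$ be finite products of $\theta$-classes in sorts that satisfy (\ref{eq:G}). Let $f:Y\to Y'$ be a bijection such that $f$ and $f^{-1}$ are given by polynomials. Then $f$ preserves the normalized product measures.
\end{lem}

\begin{proof} Choose a maximal chain of congruences from equality to $\theta$. The probability of $y\in Y$ is the product, over the layers of the chain, of the probability of $y$ within its product of cells. For each layer, $f$ induces a bijection from the product of cells at $y$ to the product of cells at $f(y)$. If the layer is rigid, this bijection must use each input coordinate exactly once, so it preserves the measure. Otherwise both measures are uniform, by Lemma \ref{lem:affine}.
\end{proof}

The next lemma turns a polynomial into an attachment.

\begin{lem} \label{lem:split} Assume (\ref{eq:G}). Let $h:A^2\to A$ be a polynomial with $h(x,x)=x$ and $h(x,y)\equiv_Ox$ for all $x,y$. Let $W$ be a $K$-class in $A$, let $o\in W$, and put
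\[
e=h(\cdot,o)^N,\qquad U=e(W),\qquad F=W\cap e^{-1}(o).
\]
Then $A=R[U,F]$ for a source $R$ on the set $(A\setminus W)\cup U$. This set meets every $O$-class of $A$.
\end{lem}

\begin{proof} We shall use the following consequence of Lemma \ref{lem:poly}(3). Let $f_y(x)$ be a polynomial in $(x,y)$ whose $O$-class does not depend on $y$. Suppose that all the $f_y$, $y\in W$, map a certain set into itself, and that one of them permutes it. Then all of them do. Indeed, if $y\equiv_{X_i}y'$, then $f_y$ and $f_{y'}$ agree modulo $O\cap X_i$, and $W$ is connected by such steps with $i\in I$.

For $y\in W$, the polynomial $e_y=h(\cdot,y)^N$ is idempotent and $O$-trivial. It fixes $y$, so it maps $W$ into itself. The consequence above shows that $e_ye_{y'}$ permutes $e_y(W)$ for all $y,y'\in W$, since this is so when $y'=y$. Hence $e=e_o$ maps $e_y(W)$ bijectively onto $U$. Put
\[
d_x(y)=e_y(ee_y)^{N-1}e(x).
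\]
This is a polynomial in $(x,y)$, and $d_x(y)\equiv_Ox$ for all $x,y\in A$. For $x,y\in W$, it is the unique point of $e_y(W)$ that $e$ maps to $e(x)$.

For $u\in U$, let $F_u=W\cap e^{-1}(u)$. The map $d_u$ sends $W$ into $F_u$. It is the identity on $F_u$, because $y\in e_y(W)$. Apply the consequence above to the family $d_ud_z$, $z\in W$, and the set $F_u$, starting from $z=u$. We find that $d_ud_o$ permutes $F_u$, and likewise that $d_od_u$ permutes $F_o=F$. Therefore
\[
x\mapsto(e(x),d_o(x))
\]
is a bijection from $W$ to $U\times F$. Its inverse is the polynomial $(u,y)\mapsto(d_ud_o)^{N-1}d_u(y)$.

Identify $W$ with $U\times F$. Since polynomials respect $X_i$, the restriction of $X_i$ to $W$ is the product of its restrictions to $U$ and $F$. Since $e$ is $O$-trivial, $(u,y)\equiv_Ou$. The involution
\[
((u,y),(u',y'))\mapsto((u,y'),(u',y))
\]
of $W\times W$ is given by polynomials, and it maps each product of two $\theta$-classes onto itself. By Lemma \ref{lem:measure}, $p(u,y)p(u',y')=p(u,y')p(u',y)$. So the measure on $W$ is a product measure.

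Restrict the relations $X_i$ to $(A\setminus W)\cup U$, and give $u\in U$ the mass $p(F_u)$. This defines $R$. The set $U$ is common to $I$ in $R$, the audience of $F$ is contained in $I$, and $A=R[U,F]$.
\end{proof}

\begin{prop} \label{prop:prime} Let $A$ be a sort that is not a coin, and let $I$ be its audience. Let $C$ be any sort.
\begin{enumerate}
\item If $G:C\times A\to A$ is a polynomial, then whether $G(c,\cdot)$ is a permutation depends only on the $K_I$-class of $c$.
\item If $h:A^2\to A$ is a polynomial and $x\mapsto h(x,x)$ is a permutation, then for every $o\in A$ at least one of $h(\cdot,o)$ and $h(o,\cdot)$ is a permutation.
\item If some composition of polynomials $A\to C\to A$ is a permutation, then $C=A$ or $|C|>|A|$.
\end{enumerate}
\end{prop}

\begin{proof} We first show that (\ref{eq:G}) holds for the audience. For the moment, let $I$ be a minimal subset of the audience for which $A$ has a non-injective $O$-trivial polynomial. Such a subset exists, since constants are $O$-trivial for the whole audience. It is non-empty, since the $X_j$ separate points. By minimality, it satisfies (\ref{eq:G}). Suppose that it is not the whole audience, so that $A$ has at least two $O$-classes.

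Let $g$ be an $O$-trivial polynomial that maps a $K$-class $W$ into itself. We claim that $g$ permutes $W$. Take $d$ for $g$ as in Lemma \ref{lem:poly}(2), and apply Lemma \ref{lem:split} to $h(x,y)=d(g(x),y)$. The source $R$ has at least two points and $A$ is prime, so $F$ is a point and $e(W)=W$. Since $e$ factors through $g$, the claim follows.

Now let $f$ be a non-injective $O$-trivial polynomial. Replacing it by $f^N$, we may assume that it is idempotent. Choose $x$ with $f(x)\neq x$, and let $W$ and $W'$ be the $K$-classes of $x$ and $f(x)$. By the claim, $W\neq W'$. Take $d$ for $f$ as in Lemma \ref{lem:poly}(2). The polynomial $g=d(\cdot,x)$ is $O$-trivial and maps $W'$ into $W$. By the claim, $gf$ permutes $W$ and $fg$ permutes $W'$. So $f:W\to W'$ is a bijection with the polynomial inverse $(gf)^{N-1}g$.

Apply Lemma \ref{lem:poly}(1) to the link with $B_P=P$, $\al=K$ and $\be=O$. It shows that every $O$-class has the same conditional probability in $W$ as in $W'$. By Lemma \ref{lem:measure}, $f$ also preserves the conditional measure on each $\theta$-class in $W$. Thus $f$ identifies the sources $W$ and $W'$, without changing what any terminal outside $I$ sees. This means that $A$ is obtained from a source on $A\setminus W$ by attaching a coin with audience $I$ along $W'$. The set $A\setminus W$ meets every $O$-class, so this contradicts primality.

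Hence $I$ is the audience and (\ref{eq:G}) holds. By Lemma \ref{lem:basic}, each of $O$, $K$ and $\theta$ has a single class in $A$.

For the first assertion, note that if $c\equiv_{X_i}c'$ with $i\in I$, then $G(c,\cdot)$ and $G(c',\cdot)$ agree modulo $X_i$. So Lemma \ref{lem:poly}(3) applies, with $U=A$.

For the second, compose $h$ with a power of $x\mapsto h(x,x)$, so that $h(x,x)=x$. By Lemma \ref{lem:split} and primality, $h(\cdot,o)^N$ is either the identity or constant. The same holds for $h(o,\cdot)^N$. It remains to see that they are not both constant. Choose a layer below $\theta$ whose cell at $o$ has more than one point, and consider the operation that $h$ induces on this cell. If the layer is rigid, $h(x,x)=x$ forces each coordinate to be taken unchanged from one of the two arguments. Then one of the two maps preserves this coordinate, and none of its powers is constant. If the layer is not rigid, take $o$ as the zero of the cell. Then $h(x,y)=Tx+(1-T)y$ for an endomorphism $T$, and $T$ and $1-T$ cannot both be nilpotent.

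In the third assertion, $|C|\geq|A|$. If equality holds, there is a polynomial bijection $A\to C$ with a polynomial inverse. It preserves all the $X_i$. So $C$ has audience $I$ and is not a coin, and therefore it too satisfies (\ref{eq:G}) and is a single $\theta$-class. By Lemma \ref{lem:measure}, the bijection preserves the measure. It is then a relabeling, and $C=A$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}} \label{sec:proof}

We keep the setting of Sections \ref{sec:germs} and \ref{sec:primes}. The last step is to find, for each prime that is not a coin, an entropy that detects it.

\begin{prop} \label{prop:detect} Let $P$ be a sort that is not a coin. There are numbers $\eta_C$, indexed by the sorts, such that
\begin{enumerate}
\item $\sum_Cm_C(S)\eta_C=\sum_Cm_C(S')\eta_C$.
\item $\eta_P>0$.
\item $\eta_C=0$ if $C\neq P$ and $|C|\leq|P|$.
\end{enumerate}
\end{prop}

\begin{proof} Let $I$ be the audience of $P$, and let $B_C$ be the set of polynomials $P\to C$. By Lemma \ref{lem:basic}, each $u\in B_C$ takes values in a single $K_I$-class. Define $u\equiv_\kappa w$ if $u$ and $w$ take values in the same $K_I$-class. Define $u\equiv_\tau w$ if, in addition, for every polynomial $G:C\times P\to P$,
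\[
x\mapsto G(u(x),x)\text{ is a permutation}\iff x\mapsto G(w(x),x)\text{ is a permutation}.
\]
Both are congruences of the invariant relation $B$. For $\tau$, change one argument of a polynomial at a time, and absorb the polynomial and its other arguments into $G$. Put
\[
\eta_C=H(B_C/\tau)-H(B_C/\kappa).
\]
The first claim follows from Corollary \ref{cor:count}. On $B_P$, the relation $\kappa$ has one class, while $\tau$ separates the identity from the constants. The measure on $B_P$ is strictly positive, so $\eta_P>0$.

Let $C\neq P$ and $|C|\leq|P|$. By Proposition \ref{prop:prime}(3), no composition of polynomials $P\to C\to P$ is a permutation. We show that $\tau=\kappa$ on $B_C$. Let $u\equiv_\kappa w$, suppose that $x\mapsto G(u(x),x)$ is a permutation, and fix $o\in P$.

Apply Proposition \ref{prop:prime}(2) to $G(u(x),y)$. As a function of $x$ it factors through $C$, so $G(u(o),\cdot)$ is a permutation. By Proposition \ref{prop:prime}(1), $G(w(x),\cdot)$ is a permutation for every $x$. Put
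\[
g(y)=G(w(y),y),\qquad h(x,y)=G(w(x),\cdot)^{N-1}(g(y)).
\]
Then $h(x,x)=x$, and $h(\cdot,o)$ factors through $C$. By Proposition \ref{prop:prime}(2) again, $h(o,\cdot)$ is a permutation, and so $g$ is a permutation. By symmetry, $u\equiv_\tau w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}] The two conditions are sufficient by Proposition \ref{prop:sufficient}. Conversely, assume that $S^\Ga\cong S'^\Ga$. The factor $\bigvee_{i\in J}\cF_i$ is a Bernoulli shift with base entropy $H_J(S)$, so the first condition follows from Theorem \ref{thm:entropy}.

A prime that is not a sort has frequency zero on both sides. For the sorts that are not coins, we argue by downward induction on the number of points. If $m_C(S)=m_C(S')$ for all sorts with $|C|>|P|$, then Proposition \ref{prop:detect} gives $m_P(S)\eta_P=m_P(S')\eta_P$. Hence $m_P(S)=m_P(S')$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}] For the first claim, apply the theorem to two decompositions of $S$. In the second, the theorem and Lemma \ref{lem:basic} show that a decomposition of $S$ contains no prime other than $P$, and that $m_P(S)=1$. The first attachment already has frequency $1$, so it is the only one. The third claim holds because entropies and frequencies are additive under products, by (\ref{eq:assoc}).
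\end{proof}

\end{document}
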